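\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{EG}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}\newcommand{\LL}{\mathbb L}
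\newcommand{\Gm}{\mathbb G_m}\newcommand{\fn}{\mathfrak n}
\newcommand{\RG}{\mathbb R\Gamma}\newcommand{\ot}{\otimes}
\newcommand{\MF}{\mathrm{MF}}\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Crit}{\mathrm{Crit}}\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tch}{\mathrm{ch}_{tw}}\newcommand{\ttd}{\widetilde{\mathrm{td}}}
\newcommand{\hkr}{\mathrm{hkr}}\newcommand{\can}{\mathfrak{can}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}

\begin{document}
\title{Riemann-Roch for matrix factorizations on Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hirzebruch-Riemann-Roch and Grothendieck-Riemann-Roch theorems for matrix factorizations on smooth Artin stacks which have a separated good moduli space, or a $\Theta$-stratification whose centres have one. No quotient presentation and no stable point is required, and the only condition on the potential is that the Euler pairing be defined. We compute Shklyarov's canonical pairing as a sum over the steps of the canonical reduction of stabilizers. We then show that the pairing is nondegenerate, although Hochschild homology is in general infinite-dimensional.
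\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix an algebraically closed field $k$ of characteristic zero. In this paper an {\em LG model} $(\cX,w)$ consists of a smooth Artin stack of finite type with affine diagonal and a function whose critical locus $\Crit(w)$ lies over $0$. Deleting other critical fibres does not change the $2$-periodic dg category $\MF(\cX,w)$ of matrix factorizations, so the last condition is harmless.

We call $(\cX,w)$ {\em proper} if the Hom complexes of $\MF(\cX,w)$ have finite-dimensional even and odd cohomology. This is what one needs in order to define the Euler characteristic $\chi(P,Q)$ and Shklyarov's canonical pairing
\[ \lan\ ,\ \ran_{\cX}: HH_*(\MF(\cX,w))\ot HH_*(\MF(\cX,-w))\to k . \]
They are related by $\chi(P,Q)=\lan \Ch(Q),\Ch(P^\vee)\ran_\cX$.

For a separated Deligne-Mumford (DM) quotient stack with the resolution property and proper critical locus, Choa, Kim and Sreedhar \cite{CKS} prove that
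\begin{equation}\label{eq:CKS}
\lan a,b\ran_\cX=\int_{I\cX}a\wedge b\wedge\ttd(\cX),\qquad
\ttd(\cX):=\frac{\mathrm{td}(T_{I\cX})}{\tch(\lambda_{-1}N^\vee_{I\cX/\cX})}.
\end{equation}
Here Hochschild classes are viewed as forms on the inertia stack $I\cX$, and a sign is absorbed in the integral; see \S\ref{sub:hkr}. When stabilizers have positive dimension the right side loses its meaning. Indeed $I\cX$ is in general singular and not proper over $\cX$, and the denominator has zeros. This happens for GIT quotients with strictly semistable points and for quivers with potential. We give a formula that covers these cases.

\subsubsection{HRR}\label{subsub:HRR}
Suppose that $\cX$ has a separated good moduli space $M$ \cite{Al}. The formula has three ingredients, constructed in \S\ref{sec:gerbes} and \S\ref{sec:reduction}.

\smallskip\noindent{\em The maximal loci.} Put $\cX_0=\cX$. Let $\cC_i\subset\cX_i$ be the locus where the stabilizer dimension is largest, and let $\cX_{i+1}$ be the semistable locus in the blow-up of $\cX_i$ along $\cC_i$. The process ends with $\cX_{m+1}=\emptyset$. Each $\cC_i$ is a gerbe over a smooth separated DM stack $\cD_i$, with fibres $BG$ for connected reductive groups $G$.

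\smallskip\noindent{\em The correction terms.} Let $N_i$ be the normal bundle of $\cC_i$ in $\cX_i$, and let $\cN_i\subset N_i$ be its null cone. Grade functions on $N_i$ by their degree along the fibres. Taking local cohomology relative to $\cC_i$, we obtain the complex
\[ \cK_i:=\big(\mathbb R\underline{\Gamma}_{\cN_i}\cO_{N_i}\big)_{\ge0}\quad\text{on }\cC_i . \]
It is the direct sum of its $G$-isotypic parts $\cK_{i,\sigma}$, each of which is perfect.

\smallskip\noindent{\em The integral.} For $\cC=\cC_i$ and sufficiently divisible $r$ there is a smooth separated DM stack $\cC^{(r)}\to\cC$, given on fibres by $BT[r]\to BG$. Here $T[r]$ is the $r$-torsion of a maximal torus. With $\fn$ the bundle of positive root spaces, we put
\begin{equation}\label{eq:integral}
\int_{I\cC}\gamma:=\lim_{r\to\infty}\int_{I\cC^{(r)}}\gamma\wedge\tch(\lambda_{-1}\fn^\vee),
\end{equation}
where each factor of $\gamma$ is first pulled back to a form on $I\cC^{(r)}$. Along the fibres these are the Riemann sums of Weyl's integration formula. For the integrands below the sequence is eventually constant, and its limit depends on no choice.

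\begin{Thm}\label{thm:HRR}
Let $(\cX,w)$ be an LG model such that $\cX$ has a separated good moduli space $M$. It is proper if and only if the image of $\Crit(w)$ in $M$ is proper over $k$. In that case, for all Hochschild classes $a,b$,
\begin{equation}\label{eq:HRR}
\lan a,b\ran_\cX=\sum_{i=0}^m\sum_\sigma\int_{I\cC_i}a\wedge b\wedge\tch(\cK_{i,\sigma})\wedge\ttd(\cD_i),
\end{equation}
with finitely many nonzero terms. In particular
\[ \chi(P,Q)=\sum_{i=0}^m\sum_\sigma\int_{I\cC_i}\ch_{HH}(Q)\wedge\ch_{HH}(P^\vee)\wedge\tch(\cK_{i,\sigma})\wedge\ttd(\cD_i). \]
\end{Thm}

If $\cX$ is DM, then $m=0$, $\cC_0=\cD_0=\cX$ and $\cK_0=\cO$, so we recover \eqref{eq:CKS}. Theorem \ref{thm:HRR} also applies, for example, to every dimension vector of a quiver with potential whose Jacobi algebra is finite-dimensional.

\subsubsection{Stratified stacks}
A {\em good stratification} of $\cX$ is a finite $\Theta$-stratification whose centres $\cF_\alpha$, including the semistable locus, have separated good moduli spaces; see \S\ref{sub:theta}. The stacks of Theorem \ref{thm:HRR} have one with a single stratum. Kempf-Ness theory gives one on $[X/G]$ whenever $X$ is smooth and $G$-equivariantly projective over an affine variety and $G$ is reductive.

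Let $\LL^\pm_\alpha$ be the parts of positive and negative weight of the cotangent complex $\LL_\cX|_{\cF_\alpha}$. Let $\cE_{\alpha,n}$ be the part of weight $n$ of
\[ \Sym\big(\LL_\alpha^-\oplus(\LL_\alpha^+)^\vee\big)\ot\det(\LL_\alpha^+)^\vee[-\mathrm{rk}\,\LL^+_\alpha]. \]

\begin{Thm}\label{thm:strat}
Let $(\cX,w)$ be an LG model with a good stratification. It is proper if and only if every $(\cF_\alpha,w)$ is proper. In that case
\begin{equation}\label{eq:strat}
\lan a,b\ran_\cX=\sum_\alpha\sum_{n\le0}\big\lan a\cdot\Ch(\cE_{\alpha,n}),\,b\big\ran_{\cF_\alpha},
\end{equation}
with finitely many nonzero terms, each given by \eqref{eq:HRR}.
\end{Thm}

\subsubsection{Duality and GRR}
In general $\MF(\cX,w)$ is not smooth and its Hochschild homology is infinite-dimensional, as $B\Gm$ shows. Nevertheless the following holds.

\begin{Thm}\label{thm:nondeg}
The canonical pairing of a proper LG model with a good stratification has zero left and right kernels.
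\end{Thm}

Let $\mathrm{RR}_\cX(a)$ be the linear form on $HH_*(\MF(\cX,-w))$ which sends $b$ to the sum of integrals given by \eqref{eq:strat} and \eqref{eq:HRR}. Consider a morphism $f:\cX\to\cY$ with $f^*v=w$. We call it {\em admissible} if $\mathbb Rf_*$ takes perfect complexes supported on $\Crit(w)$ to perfect complexes. It then induces $f_*:\MF(\cX,w)\to\MF(\cY,v)$. Proper morphisms are admissible.

\begin{Thm}\label{thm:GRR}
Let $(\cX,w)$ and $(\cY,v)$ be proper LG models with good stratifications, and let $f:\cX\to\cY$ satisfy $f^*v=w$.
\begin{enumerate}
\item If $f$ is admissible, then $f_*a$ is the unique Hochschild class with
\[ \mathrm{RR}_\cY(f_*a)=\mathrm{RR}_\cX(a)\circ f^* . \]
\item If $\cY$ is a separated DM stack, then every such $f$ is admissible. If moreover $\cX$ has a separated good moduli space, then
\[ f_*a\wedge\ttd(\cY)=\sum_{i,\sigma}\int_{I\cC_i/I\cY}a\wedge\tch(\cK_{i,\sigma})\wedge\ttd(\cD_i) \]
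in $\HH^*(I\cY,(\Omega^\bullet_{I\cY},-dv))$. The relative integral is defined as in \eqref{eq:integral}, using pushforward along $I\cC_i^{(r)}\to I\cY$.
\end{enumerate}
\end{Thm}

One would like to drop the stratification and assume properness alone. Theorem \ref{thm:nondeg} is false in that generality; see Example \ref{eg:Ga}. We do not prove an integral formula for proper LG models without a good stratification.

\subsection{On the proofs and related work}

\subsubsection{Earlier results}
The categorical HRR theorem is due to Shklyarov \cite{Shk}. The pairing was computed by Polishchuk and Vaintrob \cite{PV1} and by Brown and Walker \cite{BW} for isolated singularities, by Kim \cite{Kim} for varieties, and in \cite{CKS} for DM quotient stacks. Kundu and Sreedhar \cite{KS} extend the HKR theorem to quasi-smooth derived DM stacks. Topological GRR theorems for matrix factorizations are proved by Shoemaker \cite{Sho} for varieties, and by P\u adurariu and Toda \cite[\S6.3]{PT} for proper representable morphisms of smooth quotient stacks. The latter do not apply to the structure morphism of a stack with nontrivial stabilizers.

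\subsubsection{HRR}
The sequence $\cX_i$ is Kirwan's partial desingularization \cite{Ki2}, in the intrinsic form given by Edidin and Rydh \cite{ER}. It was used by Meinrenken and Sjamaar \cite{MS} to study Riemann-Roch numbers of singular quotients. Matrix factorizations do not descend to the quotient, and their index changes at each step. We compute the change, as an identity between functors, by applying Serre vanishing to the Rees algebra. The resulting complexes $\cK_i$ are global versions of the local cohomology of modules of covariants studied by Van den Bergh \cite{VdB}. Formula \eqref{eq:strat} is the Hochschild version of the non-abelian localization formula of Teleman-Woodward and Halpern-Leistner \cite{TW,HL3}, and we follow their argument.

\subsubsection{Duality and GRR}
For Theorem \ref{thm:nondeg} we use the semiorthogonal decompositions of \cite{HL1,HL4}. Halpern-Leistner and Pomerleano \cite{HLP} used these to reduce Hodge-de Rham degeneration on quotient stacks to the DM case. The idea of stratifying the blow-up of the maximal locus appears in \cite{IN}. That paper, like the decompositions of Bu, P\u adurariu and Toda \cite{BPT}, assumes a norm on graded points of $\cX$. We need a norm only along the maximal locus, where one always exists.

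\subsection{Conventions and notation}
Stacks are of finite type over $k$ with affine diagonal, except for the mapping stacks in \S\ref{sub:theta}. Functors are derived. Pushforward has finite cohomological dimension, commutes with colimits, and satisfies base change and the projection formula \cite{DG}. Small dg categories are taken up to Morita equivalence. We write $\Perf_Z(\cX)$ for the perfect complexes supported on a closed subset $Z$, and $\PP(V)$ for the bundle of lines in $V$. Pullbacks are often omitted from the notation.

\section{Matrix factorizations and Hochschild traces}

\subsection{The categories}
Our stacks may have few vector bundles, so we use Preygel's model \cite{Pr}. Let $\Lambda=k[\beta^{\pm1}]$ with $\deg\beta=2$. For a $k[x]$-linear dg category $\cA$, the category of $k[x]/(x)$-modules in $\cA$ is $k[\beta]$-linear. Let $\MF(\cA)$ be its base change to $\Lambda$. We put $\MF(\cX,w)=\MF(\Perf\,\cX)$, where $x$ acts by $w$.

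Thus $\MF(\cX,w)$ is the category of coherent complexes on the derived fibre $w^{-1}(0)$ modulo perfect ones. In the setting of \cite{CKS} it is Morita equivalent to the category used there \cite{PV2}, made $2$-periodic if $w=0$. We use the following standard properties; see \cite{Pr,HLP,BRTV}.

\begin{itemize}
\item[(M1)] $\MF(-)$ acts on $k[x]$-linear functors and on exact triangles of such functors. It preserves full embeddings and semiorthogonal decompositions.
\item[(M2)] There are tensor products $\MF(\cX,w)\ot_\Lambda\MF(\cX,w')\to\MF(\cX,w+w')$ and a duality $\MF(\cX,w)^{op}\simeq\MF(\cX,-w)$. They are compatible with pullback, the projection formula holds, and $\Hom(P,Q)=\RG(\cX,Q\ot P^\vee)$.
\item[(M3)] If $Z\supset\Crit(w)$, then $\MF(\Perf_Z\cX)\simeq\MF(\cX,w)$. For the zero potential and any $Z$, we have $\MF(\Perf_Z\cX)\simeq\Perf_Z(\cX)\ot\Lambda$.
\end{itemize}

No quotient presentation is involved. The constructions in (M2) are made on coherent complexes before inverting $\beta$, where they satisfy smooth descent. The first part of (M3) is the localization sequence, since $w^{-1}(0)\setminus Z$ is smooth. The second part is Koszul duality.

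Hochschild homology of $\MF$ is taken over $\Lambda$ and regarded as a $\mathbb Z/2$-graded vector space.

\subsection{Traces}
Call a closed subset $Z\subset\cX$ {\em cohomologically proper} if $\RG(\cX,E)$ is finite-dimensional for all $E\in\Perf_Z(\cX)$. This holds if $\cX$ has a good moduli space in which $Z$ has proper image, because a good moduli space morphism preserves coherence \cite{Al}. For such $Z$, the functor $\RG$ induces the {\em trace}
\[ \tau_\cX:HH_*(\Perf_Z\cX)\to k . \]
If $\cV\to\cX$ is a morphism and the preimage of $Z$ is cohomologically proper, $\tau_\cV(c)$ denotes the trace of the pullback of $c$.

Take $Z=\Crit(w)$. By (M2) and (M3), classes $a,b$ for the potentials $w,-w$ have a product $a\cdot b\in HH_*(\Perf_Z\cX)$, the grading being folded modulo $2$. The canonical pairing is by definition induced by the functor $\Hom$. Hence, if $Z$ is cohomologically proper, then $(\cX,w)$ is proper and
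\begin{equation}\label{eq:pairtrace}
\lan a,b\ran_\cX=\tau_\cX(a\cdot b).
\end{equation}

\begin{lemma}\label{lem:carry}
For each $c\in HH_*(\cA)$ there is an object $E$ with the following property. If a morphism of dg functors $\Phi\to\Psi$ on $\cA$ is invertible at $E$, then $\Phi(c)=\Psi(c)$. In particular $\Phi(E)=0$ implies $\Phi(c)=0$.
\end{lemma}

\begin{proof}
A cycle representing $c$ involves finitely many objects. Let $E$ be their direct sum. Then $c$ comes from the thick subcategory generated by $E$, on which $\Phi\simeq\Psi$.
\end{proof}

We say that $E$ {\em carries} $c$. We will combine the lemma with additivity: an exact triangle of functors $\Phi'\to\Phi\to\Phi''$ gives $\Phi(c)=\Phi'(c)+\Phi''(c)$.

\section{Deligne-Mumford stacks with supports}

In this section $\cY$ is a smooth separated DM stack.

\subsection{The HKR map}\label{sub:hkr}
Sheaves on $I\cY$ have a canonical automorphism $\can$ of finite order. The map
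\[ \hkr:HH_*(\MF(\cY,w))\to\HH^*(I\cY,(\Omega^\bullet_{I\cY},-dw)) \]
of \cite[\S4]{CKS} is the following composite. One pulls back to $I\cY$, multiplies the summand where $\can=\zeta$ by $\zeta$, restricts to affine \'etale charts, and applies the curved HKR map. This makes sense for every $\cY$. It is bijective for affine quotients by finite groups \cite[\S4]{CKS}, and hence in general by \'etale descent on the coarse space \cite{HLP}. We use bijectivity only for Theorem \ref{thm:GRR}(2).

Put $\ch_{HH}=\hkr\circ\Ch$. For a locally free factorization $P$ this is the class $\mathrm{tr}(\can\exp\hat{\mathrm{at}}(P))$ of \cite[\S5]{CKS}. For perfect complexes we write $\tch$ instead.

Each step commutes with pullback. Each step is also multiplicative, since eigenvalues multiply and the affine HKR map sends shuffle products to wedge products \cite{BW,Kim}. These compatibilities hold for presheaves of complexes. Taking the fibre of restriction to $\cY\setminus Z$, we obtain a version of $\hkr$ with supports in $Z$ which has the same compatibilities.

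The integral is the Grothendieck trace on cohomology with proper supports, normalized by $\int_{\PP^n}c_1(\cO(1))^n=1$. This normalization absorbs the sign $(-1)^{\binom{n+1}2}$ of \cite{CKS}, as one sees by applying their formula to $\PP^n$.

\subsection{The trace formula}

\begin{Prop}\label{prop:DM}
Let $Z\subset\cY$ be closed and proper over $k$. Then for $c\in HH_*(\Perf_Z\cY)$,
\[ \tau_\cY(c)=\int_{I\cY}\hkr(c)\wedge\ttd(\cY). \]
\end{Prop}

\begin{proof}
We may assume that $\cY$ is connected. Suppose first that its coarse space is quasi-projective. By \cite[\S\S4--5]{Kr}, such a stack is a quotient stack with the resolution property, and it is locally closed in a smooth proper DM stack with projective coarse space. Resolving its closure, we find a smooth compactification with projective coarse space. Replacing $\cY$ by the compactification changes neither side, and then supports can be forgotten. The assertion is now \eqref{eq:CKS} for $w=0$ and $b=\Ch(\cO)$, which is proved in \cite[\S6.4]{CKS}.

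In general, Chow's lemma \cite[\S5.7]{RG} gives a nonzero ideal on the coarse space whose blow-up is quasi-projective. Principalize its pullback to $\cY$ by blowing up smooth centres. The coarse space of the resulting stack is projective over that blow-up, hence quasi-projective. So it suffices to show that both sides are unchanged when $c$ is pulled back to the blow-up $\cY'$ of a smooth closed substack $\cW$ of positive codimension. For the left side this holds because $\cO_{\cY'}$ pushes forward to $\cO_\cY$.

For a smooth DM stack $\cV$ proper over $\cY$ and a virtual bundle $F$ on $\cV$, put
\[ J(\cV,F)=\int_{I\cV}\hkr(c)\wedge\tch(F)\wedge\ttd(\cV),\qquad J(\cV)=J(\cV,\cO). \]
A twisted Chern root $u=\zeta e^x$ of $T_\cV$ contributes to $\ttd(\cV)$ the factor $x/(1-u^{-1})$ if $\zeta=1$, and $1/(1-u^{-1})$ otherwise. We need two identities.

(a) {\em For a smooth divisor $H\subset\cV$, we have $J(H,F)=J(\cV,F\cdot(1-\cO(-H)))$.} Consider a component of $I\cV$ on which $\can$ acts on $\cO(H)$ by $\zeta$. If $\zeta\ne1$, the equation of $H$ vanishes there. So the component is also a component of $IH$, and the two integrands agree. If $\zeta=1$, the component meets $H$ transversally, and the intersection is the corresponding part of $IH$. The integrands then differ by the factor $c_1(\cO(H))$, which is the class of this intersection.

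(b) {\em For a vector bundle $V$ of positive rank on $\cV$, we have $J(\PP(V))=J(\cV)$.} Let $u_j=\zeta_je^{x_j}$ be the twisted Chern roots of $V$ on a component of $I\cV$. Over it, $I\PP(V)$ is the disjoint union of the projectivized eigenbundles $\PP(V_\zeta)$. On $\PP(V_\zeta)$ we have $\tch(\cO(1))=z=\zeta^{-1}e^h$. By the Euler sequence the relative factor of $\ttd$ is
\[ \prod_{\zeta_j=\zeta}(h+x_j)\Big/\prod_j(1-z^{-1}u_j^{-1}). \]
Its fibre integral is the residue at $z=\zeta^{-1}$ of $dz\big/\big(z\prod_j(1-z^{-1}u_j^{-1})\big)$. This form is regular at $0$ and has residue $-1$ at $\infty$. So the sum over $\zeta$ is $1$.

Now blow up $\cW\times\infty$ in $\cY\times\PP^1$, and let $N=N_{\cW/\cY}$. The fibre over $0$ is $\cY$. The fibre over $\infty$ consists of $\cY'$ and $\PP(N\oplus\cO)$, meeting transversally along $\PP(N)$. By (a) and the identity $1-st=(1-s)+(1-t)-(1-s)(1-t)$, we get the double point relation of \cite{LP}:
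\[ J(\cY)=J(\cY')+J(\PP(N\oplus\cO))-J(\PP(N)). \]
By (b), the last two terms cancel.
\end{proof}

\section{Reductive gerbes}\label{sec:gerbes}

Let $\cD$ be a smooth separated DM stack. Let $\cC\to\cD$ be a {\em reductive gerbe}, that is, a gerbe whose relative inertia is a reductive group scheme with connected fibres. \'Etale locally on $\cD$ it is $U\times BG\to U$. We treat each connected component of $\cD$ separately.

\subsection{Blocks}
The isomorphism classes of irreducible representations of $G$ form a locally constant sheaf on $\cD$. A {\em block} $\sigma$ is a connected component of its \'etale space. Since $\cD$ is normal, $\sigma$ is irreducible and hence finite over $\cD$.

The local isotypic decompositions glue to a functorial $\cO_\cD$-linear decomposition $F=\bigoplus_\sigma F_\sigma$ of quasi-coherent complexes on $\cC$. Distinct blocks are orthogonal, and a perfect complex involves finitely many of them. Only the trivial block contributes to $\RG$. We write $\sigma^*$ for the dual block.

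\subsection{The stacks $\cC^{(r)}$}\label{sub:Cr}
Let $\cB\to\cC$ parametrize the Borel subgroups of the relative inertia, and let $\cT\to\cB$ parametrize their maximal tori. Locally $\cT\to\cB\to\cC$ is $BT\to BB\to BG$. The gerbe $\cT\to\cD$ has abelian inertia, so it is banded by a torus $T$ over $\cD$. This torus splits over a finite \'etale cover, again by normality. Let $\fn$ be the bundle on $\cT$ given by the Lie algebra of the unipotent radical of $B$.

Say that a $T$-torsor on $\cT$ has {\em weight $r$} if the relative inertia $T$ acts on it through the $r$-th power map. We claim that there is a torsor of some weight $r_0>0$.

Suppose first that $T$ is split, and let $\chi$ be a character. Push forward $\cO\ot\chi$ from an \'etale chart $U\times BT$ and take a nonzero coherent subsheaf. It is torsion-free of weight $\chi$, and it is perfect because $\cT$ is smooth. Its determinant is a line bundle whose weight is a positive multiple of $\chi$. Doing this for a basis of characters and taking powers gives the torsor. In general, construct a torsor over a finite \'etale cover splitting $T$ and take its norm. This multiplies the weight by the degree of the cover.

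For a multiple $r$ of $r_0$, let $\cC^{(r)}\to\cT$ be the $(r/r_0)$-th power of this torsor. Locally on $\cD$ it is $BT[r]\to BT$. So $\cC^{(r)}\to\cD$ is a gerbe banded by $T[r]$. In particular $\cC^{(r)}$ is a smooth separated DM stack, proper and \'etale over $\cD$, and $\ttd(\cC^{(r)})$ is the pullback of $\ttd(\cD)$. Write $\phi:\cC^{(r)}\to\cC$ for the projection.

\subsection{Weyl integration}

\begin{lemma}\label{lem:Weyl}
\begin{enumerate}
\item For each block $\sigma$, the functor $F\mapsto(\phi_*F)_\sigma$ preserves perfect complexes.
\item Let $\Sigma$ be a finite set of blocks, let $\sigma\in\Sigma$, and let $r$ be large. On perfect complexes with blocks in $\Sigma$, the functor $E\mapsto E_\sigma$ has a finite $\cO_\cD$-linear filtration with quotients
\[ E\mapsto\big(\phi_*(\phi^*E\ot\textstyle\bigwedge^p\fn^\vee)\big)_\sigma[-p],\qquad p\ge0 . \]
\end{enumerate}
\end{lemma}

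\begin{proof}
Let $\psi:\cT\to\cC$ be the projection. Locally, the multiplicity of an irreducible representation $V$ in $\phi_*F$ is $(V^\vee\ot F)^{T[r]}$. This proves (1). Likewise, for $F$ on $\cT$, its multiplicity in $\psi_*F$ is $(V^\vee\ot F)^T$.

The morphism $\cT\to\cB$ is a locally trivial fibration in affine spaces $B/T$, with relative cotangent bundle $\fn^\vee$. So its relative de Rham complex resolves $\cO_\cB$. Moreover $\cO_\cB$ pushes forward to $\cO_\cC$. Hence $\cO_\cC$ has a finite filtration with quotients $\psi_*\bigwedge^p\fn^\vee[-p]$. Tensor it with $E$ and project to $\sigma$. It remains to see that the natural map
\[ \big(\psi_*(\psi^*E\ot\textstyle\bigwedge^p\fn^\vee)\big)_\sigma\to\big(\phi_*(\phi^*E\ot\bigwedge^p\fn^\vee)\big)_\sigma \]
is invertible. For $V\in\sigma$, the weights of $V^\vee\ot E\ot\bigwedge^p\fn^\vee$ lie in a finite set depending only on $\Sigma$. For large $r$, no nonzero element of this set is divisible by $r$. Then the $T$-invariants and the $T[r]$-invariants coincide.
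\end{proof}

\begin{Prop}\label{prop:gerbe}
Let $Z\subset\cC$ be closed with proper image in $\cD$, and let $c\in HH_*(\Perf_Z\cC)$. For all large multiples $r$ of $r_0$,
\[ \tau_\cC(c)=\int_{I\cC^{(r)}}\hkr(\phi^*c)\wedge\ttd(\cD)\wedge\tch(\lambda_{-1}\fn^\vee). \]
\end{Prop}

\begin{proof}
Choose $\Sigma$ containing the trivial block and the blocks of an object carrying $c$. Apply $\RG$ to Lemma \ref{lem:Weyl}(2) with $\sigma$ trivial. Additivity gives $\tau_\cC(c)=\tau_{\cC^{(r)}}(c\cdot\Ch(\lambda_{-1}\fn^\vee))$. Now apply Proposition \ref{prop:DM}.
\end{proof}

\section{Reduction of stabilizers}\label{sec:reduction}

Let $\cX$ be smooth with a separated good moduli space $\pi:\cX\to M$. By \cite[Theorem 4.12]{AHR}, each point of $M$ has an \'etale neighbourhood $\Spec A^G$ over which $\cX$ is $[\Spec A/G]$. Here $A$ is smooth, and $G$ is the reductive, possibly disconnected, stabilizer of the closed point of the fibre. We call these neighbourhoods {\em charts}.

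\subsection{One step}\label{sub:step}
We recall the construction of \cite{Ki2,ER}, checking that what we use of it needs no stable point. Let $d$ be the largest dimension of a stabilizer, and let $\cC$ be the reduced closed substack where it is attained. Let $\cI$ be its ideal and $N$ its normal bundle.

A chart meeting $\cC$ has $\dim G=d$, and there $\cC=[(\Spec A)^{G^\circ}/G]$. So $\cC$ is smooth, and the fibres of $N$ have no nonzero $G^\circ$-invariant vector. Rigidifying $\cC$ along the identity components of its stabilizers \cite[Appendix A]{AOV} gives a reductive gerbe $\cC\to\cD$. Locally $\cD=[(\Spec A)^{G^\circ}/\pi_0G]$, so $\cD$ is a smooth DM stack which is proper over $M$.

Let $q:\tX\to\cX$ be the blow-up of $\cC$, with exceptional divisor $\PP(N)$ and $\cO(1)=\cO(-\PP(N))$. Let $\cX'\subset\tX$ be the open substack where $\cO(n)$ is generated by a local section of $\pi_*\cI^n$ for some $n>0$, and let $\cU$ be its complement. In a chart, $\cX'$ is the GIT semistable locus. So it has the good moduli space $\mathrm{Proj}_M\bigoplus_n\pi_*\cI^n$, which is projective over $M$.

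Since $\pi_*$ is exact, $\pi_*\cI^n\to\pi_*\Sym^nN^\vee$ is surjective. Hence $\cU\cap\PP(N)$ is the projectivization of the null cone $\cN\subset N$, the common zero locus of the invariants of positive degree.

The stabilizers of $\cX'$ have dimension less than $d$. Indeed, a point of $\tX$ with a $d$-dimensional stabilizer is a $G^\circ$-stable line in a fibre of $N$. The group $G^\circ$ acts on it by a nontrivial character, so the line lies in $\cN$. Thus the sequence $\cX_{i+1}=\cX_i'$ of \S\ref{subsub:HRR} terminates.

\begin{lemma}\label{lem:crit}
The critical loci of $w$ on $\cC$, on $\cC^{(r)}$ and on $\tX$ lie over $\Crit(w)$.
\end{lemma}

\begin{proof}
At a point of $\cC$ the covector $dw$ is $G^\circ$-invariant, so it has no component in $N^\vee$. Hence $\Crit(w|_\cC)=\cC\cap\Crit(w)$. The function $w|_\cC$ descends to $\cD$, and both $\cC$ and $\cC^{(r)}$ are smooth over $\cD$. This settles $\cC^{(r)}$. Finally $\PP(N)\to\cC$ is smooth, and $q$ is an isomorphism away from $\cC$. This settles $\tX$.
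\end{proof}

\subsection{Two finiteness statements}
We use the following form of Serre's theorem. Let $R$ be a nonnegatively graded noetherian ring and $L$ a finitely generated graded module. Then the $R_0$-modules $H^j_{R_+}(L)_n$ are finitely generated, and they vanish for all $j$ when $n\gg0$.

Let $\cK=\bigoplus_{n\ge0}\cK^n$, where $\cK^n$ is the degree $n$ part of $\mathbb R\underline\Gamma_\cN\cO_N$, viewed on $\cC$. If $p:\PP(N)\cap\cX'\to\cC$ is the projection, then
\begin{equation}\label{eq:Kn}
\cK^n=\mathrm{fib}\big(\Sym^nN^\vee\to p_*\cO(n)\big).
\end{equation}

\begin{lemma}\label{lem:Serre}
\begin{enumerate}
\item For each block $\sigma$, the complex $\cK_\sigma$ is perfect.
\item For $F\in\Perf(\tX)$, we have $\RG_\cU(\tX,F(n))=0$ when $n\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a chart, let $S$ be the coordinate ring of $N$ and let $R=S^{G^\circ}$. Then $R_0$ is the coordinate ring of $(\Spec A)^{G^\circ}$, and $\cN$ is cut out by $R_+$. The multiplicity in $\cK$ of an irreducible $G^\circ$-module $V$ is $\RG_{R_+}((V^\vee\ot S)^{G^\circ})_{\ge0}$. The module of covariants $(V^\vee\ot S)^{G^\circ}$ is finite over $R$. So this complex has bounded coherent cohomology over the regular ring $R_0$.

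(2) It suffices to prove the vanishing over each of finitely many charts covering $M$, for a coherent sheaf $F$. Let $S$ now be the Rees algebra of $\cI$, let $R=S^G$, and let $L=\bigoplus_{n\ge0}H^0(\mathrm{Proj}\,S,F(n))^G$. This is a finitely generated $R$-module. For $n\gg0$ we have $\RG(\tX,F(n))=L_n$. Choose homogeneous generators $s_j$ of $R_+$. The affine open sets $\{s_j\ne0\}$ cover the semistable locus. So $\RG(\cX',F(n))$ is the degree $n$ part of the \v Cech complex of $L$ with respect to the $s_j$. The fibre of restriction from $\tX$ to $\cX'$ is therefore $\RG_{R_+}(L)_n$, which vanishes for $n\gg0$.
\end{proof}

\subsection{The change of the trace}

\begin{Prop}\label{prop:step}
Let $Z\subset\cX$ be closed with proper image in $M$, and let $c\in HH_*(\Perf_Z\cX)$. Then
\[ \tau_\cX(c)=\tau_{\cX'}(c)+\sum_\sigma\tau_\cC\big(c\cdot\Ch(\cK_\sigma)\big), \]
with finitely many nonzero terms.
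\end{Prop}

\begin{proof}
The traces are defined because the good moduli spaces of $\cX'$ and $\cC$ are proper over $M$. On a component of $\cX$ contained in $\cC$ we have $\cX'=\emptyset$ and $\cK=\cO$, and there is nothing to prove. So we may assume that $\cC$ has positive codimension. Then $q_*\cO_{\tX}=\cO_\cX$.

For $n\ge0$ define a functor on $\Perf_Z(\cX)$ by
\[ \Phi_n(E)=\RG_\cU(\tX,q^*E(n))=\mathrm{fib}\big(\RG(\tX,q^*E(n))\to\RG(\cX',q^*E(n))\big). \]
Its values are finite-dimensional. Additivity gives $\tau_\cX(c)=\tau_{\cX'}(c)+\Phi_0(c)$.

The sheaf $\cO_{\PP(N)}(n)$ pushes forward to $\Sym^nN^\vee$ on $\cC$. So the sequence $0\to\cO(n+1)\to\cO(n)\to\cO_{\PP(N)}(n)\to0$ and \eqref{eq:Kn} give an exact triangle of functors
\[ \Phi_{n+1}\to\Phi_n\to\RG(\cC,-\ot\cK^n). \]
Let $E$ carry $c$. By Lemma \ref{lem:Serre}(2), $\Phi_n(E)=0$ for $n\gg0$. By Lemma \ref{lem:carry}, $\Phi_0(c)$ is therefore the image of $c$ under $\RG(\cC,-\ot\bigoplus_{j<n}\cK^j)$ for all large $n$. Only the finitely many blocks $\sigma$ for which $\sigma^*$ occurs in $E|_\cC$ contribute. For these blocks and large $n$, Lemma \ref{lem:Serre}(1) gives $\bigoplus_{j<n}\cK^j_\sigma=\cK_\sigma$.
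\end{proof}

\begin{Rmk}
One can trade local cohomology for vector bundles. Since $q_*\cO(n)=\cI^n$ for $n>0$, Lemma \ref{lem:Serre}(2) and the $\cI$-adic filtration of $\cO/\cI^n$ give
\[ \tau_\cX(c)=\tau_{\cX'}\big(c\cdot\Ch(\cO(n))\big)+\sum_{j<n}\tau_\cC\big(c\cdot\Ch(\Sym^jN^\vee)\big),\qquad n\gg0 . \]
So in \eqref{eq:HRR} we may replace $\cK_i$ by $\bigotimes_{l<i}\cO_{\cX_{l+1}}(n_l)\ot\bigoplus_{j<n_i}\Sym^jN_i^\vee$. Here $0\ll n_0\ll\dots\ll n_m$ depend on $a$ and $b$.
\end{Rmk}

\section{Good stratifications}

\subsection{$\Theta$-strata}\label{sub:theta}
Let $\cX$ be smooth and let $\Theta=[\mathbb A^1/\Gm]$. A {\em $\Theta$-stratum} is an open and closed substack $\cS\subset\mathrm{Map}(\Theta,\cX)$ on which evaluation at $1$ is a closed immersion \cite{HL2}. Its {\em centre} $\cF$ is its preimage in $\mathrm{Map}(B\Gm,\cX)$. Restriction to $0$ gives a retraction $\gr:\cS\to\cF$, and $\Perf(\cF)$ is the orthogonal sum of its weight parts $\Perf(\cF)_n$. We allow the stratum of constant maps, for which $\cS=\cF=\cX$.

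A good stratification is a finite chain of open substacks from $\emptyset$ to $\cX$, in which each member is the complement of a $\Theta$-stratum of the next, and all centres have separated good moduli spaces.

We use the following results of Halpern-Leistner \cite{HL4}; see also \cite[Theorem 2.10]{HL1} and \cite[\S5]{HL3}.
\begin{itemize}
\item[(T1)] $\cS$ and $\cF$ are smooth, and $\LL_\cX|_\cF=\LL^-\oplus\LL_\cF\oplus\LL^+$ according to the sign of the weight. The summand $\LL^+$ is the restriction of the conormal bundle $N_\cS^\vee$.
\item[(T2)] Every $F\in\Perf(\cS)$ has a functorial finite filtration with quotients $\gr^*(F|_\cF)_n$. The weight parts of $\gr_*\cO_\cS$ are perfect, vanish in positive weight, and have the same classes in $K_0$ as those of $\Sym\,\LL^-$.
\item[(T3)] Pullback to $\cS$ followed by pushforward to $\cX$ embeds each $\Perf(\cF)_n$ fully faithfully in $\Perf(\cX)$. These categories, together with one further subcategory on which restriction to $\Perf(\cX\setminus\cS)$ is an equivalence, form a semiorthogonal decomposition.
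\end{itemize}

Maps from $\Theta$ to a DM stack are constant, so every morphism from $\cS$ to a DM stack factors through $\gr$. In particular the functors in (T3) are $k[x]$-linear, and by (M1) statement (T3) also holds for $\MF$. Since $dw$ has weight zero, (T1) shows that $\Crit(w|_\cF)$ is the preimage of $\Crit(w)$.

\begin{Prop}\label{prop:loc}
Let $\cX$ have a good stratification. Let $Z\subset\cX$ be a closed subset whose preimage in each centre $\cF_\alpha$ is cohomologically proper. Then $Z$ is cohomologically proper, and for $c\in HH_*(\Perf_Z\cX)$,
\[ \tau_\cX(c)=\sum_\alpha\sum_{n\le0}\tau_{\cF_\alpha}\big(c\cdot\Ch(\cE_{\alpha,n})\big), \]
with finitely many nonzero terms.
\end{Prop}

\begin{proof}
Let $\cS$ be the closed stratum and $\cF$ its centre. By induction and the triangle $\RG_\cS(\cX,-)\to\RG(\cX,-)\to\RG(\cX\setminus\cS,-)$, it suffices to treat the first functor. It has an exhaustive increasing filtration by pole order, with quotients
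\[ E\mapsto\RG(\cS,E\ot V_j),\qquad V_j=\Sym^jN_\cS\ot\det N_\cS[-\mathrm{rk}\,N_\cS],\quad j\ge0 . \]
By (T2), the $j$-th quotient has a functorial filtration, finite for each $E$, whose associated graded is
\[ \RG\big(\cF,(E\ot V_j)|_\cF\ot\gr_*\cO_\cS\big). \]
Only the weight zero part contributes. It is perfect and supported over $Z$, so its cohomology is finite-dimensional. It vanishes once $j$ exceeds the highest weight of $E|_\cF$, because $N_\cS$ has negative weights. This proves finiteness. Now take $E$ carrying $c$, and apply Lemma \ref{lem:carry}, additivity and the last part of (T2).
\end{proof}

\subsection{Proper LG models}

\begin{Prop}\label{prop:proper}
An LG model with a good stratification is proper if and only if, for each $\alpha$, the image of $\Crit(w|_{\cF_\alpha})$ in the good moduli space of $\cF_\alpha$ is proper. In that case $\Crit(w)$ is cohomologically proper.
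\end{Prop}

\begin{proof}
Sufficiency and the last assertion follow from Proposition \ref{prop:loc}. Conversely, let $(\cX,w)$ be proper. By (T3), each weight part of each $\MF(\cF_\alpha,w)$ embeds in $\MF(\cX,w)$. So every $(\cF_\alpha,w)$ is proper, and we may assume that $\cX$ has a separated good moduli space $\pi:\cX\to M$.

Suppose that $\pi(\Crit(w))$ is not proper. By Chow's lemma it contains a closed integral curve $C$ which is not proper, hence is affine. Let $\cW=\Crit(w)\cap\pi^{-1}(C)$ with its reduced structure. Regard $P=\cO_\cW$ as an object of $\MF(\cX,w)$. Since $H^0\Hom(P,P)$ is finite-dimensional, some nonzero $g\in\cO(C)$ acts on $P$ by zero.

Delete from $\cX$ the fibres over the zeros of $g$. Then $\cW$ remains nonempty, and $P$ becomes zero in $\MF$. This means that $\cO_\cW$ is perfect on the derived fibre $w^{-1}(0)$. Pass to a smooth atlas and choose a smooth closed point of $\cW$. Its residue field is perfect over $\cO_\cW$, hence over $\cO_{w^{-1}(0)}$. This is impossible at a critical point of $w$.
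\end{proof}

\subsection{Stratifying the blow-up}
For a smooth stack $\cV$, let $e(\cV)$ be the largest dimension of a Zariski tangent space. If $\cV$ is connected, this is $\dim\cV$ plus the largest dimension of a stabilizer.

\begin{lemma}\label{lem:blowstrat}
In the situation of \S\ref{sub:step}, suppose that $\cX$ is connected and $\cC\ne\cX$. Then $\tX$ has a good stratification such that each nonempty centre $\cF$ satisfies $e(\cF)<e(\cX)$ and has a good moduli space which is proper over $M$.
\end{lemma}

\begin{proof}
On each component of $\cC$, consider the cocharacter lattice of the torus $T$ of \S\ref{sub:Cr}. The monodromy group is finite and normalizes the Weyl group. So we can choose a positive definite integral quadratic form invariant under both. This assigns a length to every cocharacter of the stabilizer of a point of $\cC$.

For a map $\theta:\Theta\to\tX$, let $\mu(\theta)$ be the Hilbert-Mumford weight of $\cO(1)$, with the sign for which positive values destabilize. The bundle $\cO(1)$ is trivial away from $\PP(N)$. So $\mu(\theta)>0$ forces $\theta(0)$ to lie over $\cC$, and then the length $\|\theta\|$ is defined.

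Shrink the charts so that each meets $\cC$ in an empty or connected substack. In the first case no point is unstable. In the second case the blow-up is $[\widetilde X/G]$, with $\widetilde X$ smooth and projective over $\Spec A$, and our length is a conjugation-invariant norm on cocharacters of $G$.

We apply the theory of Kempf, Hesselink, Kirwan and Ness \cite{Ke,Ki1}, in the form of \cite{HL2,IN}. Every unstable point has a unique primitive $\theta$ maximizing $\mu(\theta)/\|\theta\|$. These maps form a finite $\Theta$-stratification, indexed by the value of the maximum. Each unstable centre is a disjoint union of stacks $[F_\lambda^{ss}/G_\lambda]$. Here $\lambda$ is a cocharacter with centralizer $G_\lambda$, $F_\lambda$ is a union of components of $\widetilde X^\lambda$ on which $\mu>0$, and $F^{ss}_\lambda$ is a GIT semistable locus.

The variety $F_\lambda$ lies in the exceptional divisor. So it is projective over $(\Spec A)^{G^\circ}$, on which $G$ acts through a finite group. Its GIT quotient is therefore projective over $\Spec A^G$. Moreover
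\[ e([F^{ss}_\lambda/G_\lambda])\le\dim F_\lambda<\dim\widetilde X=e(\cX). \]

The maximizing property does not refer to the chart, and the formation of $\mathrm{Map}(\Theta,\tX)$ and $\mathrm{Map}(B\Gm,\tX)$ commutes with base change on $M$. So the strata and their centres descend. Their good moduli spaces descend too, by uniqueness and compatibility with base change \cite{Al}.

The remaining centre is $\cX'$. If nonempty, it has the same dimension as $\cX$ and smaller stabilizers, so $e(\cX')<e(\cX)$.
\end{proof}

\section{Riemann-Roch on Artin stacks}

\subsection{Proof of Theorems \ref{thm:HRR} and \ref{thm:strat}}
Both properness criteria follow from Proposition \ref{prop:proper}. Put $Z=\Crit(w)$ and $c=a\cdot b$, so that $\lan a,b\ran_\cX=\tau_\cX(c)$ by \eqref{eq:pairtrace}. Then \eqref{eq:strat} is Proposition \ref{prop:loc}.

Suppose that $\cX$ has a separated good moduli space $M$. The good moduli spaces of the $\cX_i$ are proper over $M$. So we can iterate Proposition \ref{prop:step} to get the finite sum
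\[ \tau_\cX(c)=\sum_{i=0}^m\sum_\sigma\tau_{\cC_i}\big(c\cdot\Ch(\cK_{i,\sigma})\big). \]
Each $\cC_i^{(r)}$ is proper over $M$, so the preimage of $Z$ in it is proper. By Lemma \ref{lem:crit} this preimage contains the critical locus. The complexes $(\Omega^\bullet,\mp dw)$ on $I\cC_i^{(r)}$ are therefore exact away from it, and the forms attached to $a$ and $b$ lift uniquely to cohomology with these supports. Proposition \ref{prop:gerbe} and the multiplicativity of $\hkr$ give
\[ \tau_{\cC_i}\big(c\cdot\Ch(\cK_{i,\sigma})\big)=\int_{I\cC_i}a\wedge b\wedge\tch(\cK_{i,\sigma})\wedge\ttd(\cD_i). \]
They also show that the limit \eqref{eq:integral} is attained and is independent of the chosen torsor. This proves \eqref{eq:HRR}. \qed

\subsection{Proof of Theorem \ref{thm:nondeg}}
Call a proper LG model {\em nondegenerate} if for every $a\ne0$ there is $b$ with $\lan a,b\ran\ne0$. The hypotheses are symmetric in $w$ and $-w$, so it suffices to prove this property.

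\smallskip\noindent{\em Step 1: separated DM stacks.} Such stacks are perfect \cite{HR}. By \cite{Pr}, $\MF(\cX,w)$ is then smooth over $\Lambda$, and it is proper when the critical locus is proper. The canonical pairing of a smooth proper dg category is nondegenerate \cite{Shk}, \cite[\S1.2]{PV1}.

\smallskip\noindent{\em Step 2: reductive gerbes.} Let $\cX=\cC$, and choose a block $\sigma$ in which $a$ has a nonzero component. We will find $b$ in the block $\sigma^*$. Such a class pairs trivially with the other components of $a$, so we may assume that $a$ lies in the block $\sigma$.

Apply (M1) to Lemma \ref{lem:Weyl}(2) with $\Sigma=\{\sigma\}$. For large $r$ we get
\[ a=\sum_p(-1)^p\Big(\phi_*\big(\phi^*a\cdot\Ch(\textstyle\bigwedge^p\fn^\vee)\big)\Big)_\sigma . \]
Hence $\phi^*a\ne0$. The DM model $(\cC^{(r)},w)$ has proper critical locus, so Step 1 gives $b'$ with $\lan\phi^*a,b'\ran\ne0$. The class $b=(\phi_*b')_{\sigma^*}$ is defined by Lemma \ref{lem:Weyl}(1). By the projection formula, $\lan a,b\ran=\lan\phi^*a,b'\ran\neq0$.

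\smallskip\noindent{\em Step 3: from the centres to the stack.} Suppose that $\cX$ has a good stratification whose centres are nondegenerate. Their weight parts are orthogonal summands, so they have nondegenerate pairings too. By (T3), $\MF(\cX,w)$ has a semiorthogonal decomposition into categories $\cA_j$ with nondegenerate pairings, ordered so that $\Hom(\cA_j,\cA_i)=0$ for $j>i$.

Its Hochschild homology is $\bigoplus_jHH_*(\cA_j)$. Write $a=\sum a_i\neq0$, and let $j$ be the largest index with $a_j\ne0$. Choose $b\in HH_*(\cA_j^{op})$ with $\lan a_j,b\ran\ne0$. Semiorthogonality gives $\lan a_i,b\ran=0$ for $i<j$. So $\lan a,b\ran\ne0$.

\smallskip\noindent{\em Step 4: stacks with a separated good moduli space.} We may assume that $\cX$ is connected, and we use induction on $e(\cX)$. If $\cC=\cX$, Step 2 applies. This includes the case $e(\cX)=0$.

Otherwise stratify $\tX$ as in Lemma \ref{lem:blowstrat}. By Lemma \ref{lem:crit} and \S\ref{sub:theta}, the critical locus on each centre lies over $\Crit(w)$. It therefore has proper image in the good moduli space of that centre. By Proposition \ref{prop:proper}, the centres and $(\tX,w)$ are proper LG models. The centres are nondegenerate by induction, so $(\tX,w)$ is nondegenerate by Step 3.

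If $a\ne0$, then $q^*a\ne0$ because $q_*q^*\simeq\mathrm{id}$. Choose $b'$ with $\lan q^*a,b'\ran\ne0$. Then $\lan a,q_*b'\ran\ne0$ by the projection formula.

\smallskip
The theorem follows from Steps 3 and 4. \qed

\subsection{GRR}
We prove Theorem \ref{thm:GRR}. If $f$ is admissible, then $f_*$ is defined on $\MF(\cX,w)$ by (M1) and (M3). The projection formula gives
\begin{equation}\label{eq:adj}
\lan f_*a,b\ran_\cY=\lan a,f^*b\ran_\cX .
\end{equation}
By Theorems \ref{thm:HRR} and \ref{thm:strat}, this is the identity in (1). Uniqueness is Theorem \ref{thm:nondeg}.

Now let $\cY$ be a separated DM stack. The restriction of $f$ to each stratum factors through its centre. So the finiteness argument of Proposition \ref{prop:loc} applies with $f_*$ in place of $\RG$. This reduces admissibility to the case where $\cX$ has a separated good moduli space. Let $\cW$ be the reduced critical locus and $W$ its good moduli space, which is proper. The morphism $\cW\to\cY$ factors as
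\[ \cW\to\cW\times\cY\to W\times\cY\to\cY . \]
The first map is finite, the second is a base change of $\cW\to W$, and the third is proper. All three preserve coherence, so $f$ is admissible by d\'evissage.

The map $\hkr$ is bijective for $\cY$, and $\ttd(\cY)$ is invertible. So by Proposition \ref{prop:DM} and Step 1 above, integration pairs the finite-dimensional spaces $\HH^*(I\cY,(\Omega^\bullet,\mp dv))$ perfectly. Pushforward along $I\cC_i^{(r)}\to I\cY$ means the transpose of pullback for the integration pairings. For a proper morphism this is the usual pushforward.

Let $b$ run through a basis of $HH_*(\MF(\cY,-v))$. By Theorem \ref{thm:HRR}, pairing the two sides of the formula in (2) with $b$ gives the two sides of \eqref{eq:adj}. As the basis is finite, the limits are attained, the sum is finite, and the formula follows. \qed

\subsection{Examples}

\begin{EG}
Let $\Gm$ act on $\mathbb A^2$ with weights $(1,-1)$. Take $\cX=[\mathbb A^2/\Gm]$ and $w=(xy)^s$ with $s\ge1$. Then $\cC_0=B\Gm$, and $\cX_1=\cC_1=[\mathbb A^1/\mu_2]$ is given by $x=y$. By \eqref{eq:Kn}, $\cK_0[1]$ has as a basis the monomials $x^iy^j$ with $i+j\ge0$ and $\min(i,j)<0$. So $\cK_0$ has character $-\sum_{\ell\in\mathbb Z}\lfloor|\ell|/2\rfloor t^\ell$.

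Let $c_P(t)$ be the supercharacter of the fibre of $P$ at the origin, and write $c_P(t^{-1})c_Q(t)=\sum c_\ell t^\ell$. The untwisted sector of $\cC_1$ contributes nothing to $\chi$, since its twisted Hodge cohomology is odd. Theorem \ref{thm:HRR} reads
\[ \chi(P,Q)=\frac{c_P(-1)\,c_Q(-1)}4-\sum_\ell\Big\lfloor\frac{|\ell|}2\Big\rfloor c_\ell . \]
For $P=Q=(x^s,y^s)$ this is $1+(s-1)$ if $s$ is odd, and $0+s$ if $s$ is even. Directly, the cohomology of $\Hom(P,P)$ is $(k[x,y]/(x^s,y^s))^{\Gm}$, which has dimension $s$. So the Kirwan resolution alone can miss the whole index.
\end{EG}

\begin{EG}\label{eg:Ga}
The LG model $(B\mathbb G_a,0)$ is proper and has no good stratification. Here $\RG$ is the fibre of an endomorphism of the forgetful functor, namely the action of a generator of the Lie algebra. By additivity the trace vanishes, and so does the canonical pairing. However $\Ch(\cO)\ne0$, since it restricts to $1$ on the point. So properness alone does not imply nondegeneracy.
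\end{EG}

\end{document}
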